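\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\db}{\bar\partial}
\newcommand{\Mt}{\widetilde M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{$p$-harmonic homotopy equivalences onto\\ nonpositively curved surfaces are injective}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Schoen--Yau injectivity theorem for $p$-harmonic maps between closed surfaces, for all $1<p<\infty$. We also prove that the Schatten $p$-harmonic maps of Daskalopoulos and Uhlenbeck are homeomorphisms for almost every hyperbolic target.
\end{abstract}

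\section{Introduction}

\subsection{Main results}

In the whole text, $M$ and $N$ are closed, connected, oriented Riemannian surfaces of the same genus $g\geq 2$.

\begin{theo}\label{thA}
Let $1<p<\infty$ and assume that $N$ has nonpositive curvature. Then every $p$-harmonic map $u:M\to N$ that is homotopic to a diffeomorphism is a $C^\infty$ diffeomorphism.
\end{theo}

A map is {\it $p$-harmonic} if it is continuous, belongs to $W^{1,p}$, and is a critical point of $\int_M|du|^p$. Here $|du|^2=s_1^2+s_2^2$, where $s_1\geq s_2\geq 0$ are the singular values of $du$.

Replacing $|du|^p$ by $s_1^p+s_2^p$, one obtains the {\it Schatten $p$-harmonic} maps. We say that $u$ {\it collapses an annulus} onto a simple closed curve $c$ if there is a homeomorphism $u^{-1}(c)\simeq c\times[0,1]$ under which $u$ is the first projection.

\begin{theo}\label{thB}
Let $2<p<\infty$, assume that $N$ is hyperbolic, and let $u:M\to N$ be a Schatten $p$-harmonic map homotopic to a diffeomorphism.

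$a)$ There are disjoint simple closed geodesics $c_1,\dots,c_k$ of $N$, with $0\leq k\leq 3g-3$, such that $u$ collapses an annulus onto each $c_i$ and is a homeomorphism from the complement of these annuli to $N\setminus\bigcup c_i$.

$b)$ Fix $M$ and $p$. For $N$ outside a meagre subset of measure zero of the Teichm\"uller space, $u$ is a homeomorphism.
\end{theo}

\subsection{A few comments}

For $p=2$, Theorem \ref{thA} is the theorem of Schoen and Yau \cite{SY}; see also Sampson \cite{Sa}. For the existence and uniqueness of $p$-harmonic maps in a homotopy class, see Wei \cite{We}. When $p\neq2$ the equation degenerates at the zeros of $du$, so that smoothness is part of the conclusion. To our knowledge, Theorem \ref{thA} was not known for any $p\neq 2$, even for hyperbolic surfaces.

Earlier injectivity theorems for $p$-harmonic maps concern the Dirichlet problem. Alessandrini and Sigalotti \cite{AS} treated pairs of $p$-harmonic functions. Iwaniec, Kovalev and Onninen \cite[Question 6.1]{IKvO} asked for a Rad\'o--Kneser--Choquet theorem for $p$-harmonic maps. It was obtained for plane domains by Iwaniec, Koski and Onninen \cite{IKO}, \cite{IO}. Adamowicz, J\"a\"askel\"ainen and Koski \cite{AJK} extended it, under geometric restrictions, to Riemannian surfaces with boundary. These proofs combine a homotopy with a minimum principle for $|du|^{p-2}{\rm Jac}(u)$, which carries a lower bound from the boundary to the interior.

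We follow the scheme by which Benoist and Hulin \cite{BH} proved that harmonic quasi-isometries of pinched Hadamard surfaces are injective. One deforms the problem to a known case, and one bounds the Jacobian from below for those solutions that are already known to be diffeomorphisms. They deform the target metric, and we deform the energy. Their bound rests on the Bochner equations for harmonic maps and on a lemma of Heinz. For $p\neq2$ we use the function of \cite{IKO} and \cite{AJK}, but there is no boundary to start from. The new point is an a priori $H^1$ bound for its logarithm (Lemma \ref{lemH1}).

Daskalopoulos and Uhlenbeck \cite{DU1}, \cite{DU2} introduced Schatten $p$-harmonic maps as an analytic approach to Thurston's best Lipschitz maps \cite{Th}. They proved existence, uniqueness and an $H^1$ estimate, and they constructed a conjugate map. Thurston's maps are homeomorphisms by construction, and Theorem \ref{thB} tells to what extent the variational maps are. Their equation degenerates wherever $du$ is not invertible. We do not claim that the exceptional set in $b)$ is empty.

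\subsection{Structure of the paper}

Chapter \ref{chback} collects standard facts on convex isotropic energies.

Chapter \ref{chfam} sets up two deformations of the Dirichlet energy and states the three propositions on which the theorems rest.

Chapter \ref{chjac} contains the lower bound for the Jacobian of $p$-harmonic diffeomorphisms, which completes the proof of Theorem \ref{thA}.

In Chapter \ref{chapp} we approximate Schatten $p$-harmonic maps by diffeomorphisms. We determine their fibres in Chapter \ref{chfib}. In Chapter \ref{chtw} we show that a collapsed annulus disappears under every nontrivial twist of the target.

\section{Background}\label{chback}
\begin{quote}
This chapter deals with uniqueness, deformation and compactness of solutions. The arguments are the usual ones for harmonic maps.
\end{quote}

\subsection{Isotropic energies}

The curvatures are denoted by $K_M$ and $K_N\leq 0$. We fix the homotopy class of a diffeomorphism, which we may assume to preserve the orientation. All maps $M\to N$ belong to this class, and $J$ denotes the Jacobian.

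Our energies are $E(u)=\int_MW(du)$, where the function $W$ on $2\times2$ matrices is $C^1$, strictly convex, and depends only on the singular values. If $Fe_i=s_if_i$ in orthonormal bases, then $DW(F)=F\sigma$, where $\sigma e_i=\sigma_ie_i$ and $\sigma_i>0$ whenever $s_i>0$. We write $P=DW(du)$. A {\it solution} is a continuous $W^{1,p}$ map such that $\dv P=0$, in the sense that $\int_M\ip P{\nabla Y}=0$ for all continuous $W^{1,p}$ sections $Y$ of $u^*TN$.

We use two classical inequalities on $M$, see \cite[Theorems 7.15 and 8.17]{GT}. By {\it Trudinger's inequality}, a bound on $\|f\|_{H^1}$ gives a bound on $\int e^{cf^2}$ for some $c>0$. By {\it Moser's inequality}, if $f\geq0$ and $\dv(A\nabla f)\geq-Cf$ with $A$ bounded and uniformly elliptic, then $\sup f\leq C'\|f\|_{L^2}$, and hence $\sup f\leq C'^2\|f\|_{L^1}$.

\subsection{Convexity}

\begin{lem}\label{lemconv}
Let $u,u':\Mt\to\widetilde N$ be continuous $W^{1,p}_{\rm loc}$ maps between the universal covers, and let $Y=\exp_u^{-1}(u')$. Then, almost everywhere,
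$$W(du')\geq W(du)+\ip{DW(du)}{\nabla Y}.$$
Where equality holds, $\nabla Y=0$. If moreover $K_N<0$ and $du$ is invertible at such a point, then $Y=0$ there.
\end{lem}

\begin{proof}
Let $u_s=\exp_u(sY)$, and let $F_s$ be $du_s(x)$ read in a parallel frame. The Jacobi equation is $F_s''=R_sF_s$, where $R_s\geq0$ is $-K_N|Y|^2$ times the projection on the normal to the geodesic. By convexity of $W$, the lower second symmetric derivative of $s\mapsto W(F_s)$ is at least
$$\ip{DW(F_s)}{R_sF_s}=\textstyle\sum_i\sigma_i\ip{R_sF_se_i}{F_se_i}\geq0 .$$
So this function is convex, which gives the inequality. In case of equality it is affine, so that $R_sF_s=0$ for all $s$. This proves the last claim. It also shows that $F_s$ is affine, and strict convexity forces $\nabla Y=F_0'=0$.
\end{proof}

The bundle $u^*TN$ has Euler number $2-2g\neq0$, so it has no nonzero parallel section. Integrating Lemma \ref{lemconv} over $M$, we see that {\it a solution is the unique minimizer of $E$ in the homotopy class}.

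\subsection{Smooth solutions}

Let $u$ be a smooth solution, with $W$ smooth near the values of $du$. In an orthonormal frame, set
$$Z^i=\textstyle\sum_k\ip{(\nabla_kP)e_i}{du\,e_k},\qquad Q=\sum_kD^2W(du)(\nabla_kdu,\nabla_kdu)\geq 0.$$
Commuting derivatives and using $\dv P=0$ gives the Bochner formula
\begin{equation}\label{eqboch}
\dv Z=Q+K_M\ip P{du}-K_N(\sigma_1+\sigma_2)J^2 .
\end{equation}
In particular,
\begin{equation}\label{eqQ}
\textstyle\int_MQ\leq\|K_M\|_\infty\int_M\ip P{du}.
\end{equation}

\begin{lem}\label{lemdef}
Let $W_t$ be a family of integrands as above. Assume that $W_t(F)$ is smooth in $(t,F)$, with $D^2W_t>0$, for $F$ in an open set $\mathcal O$.

$a)$ A smooth solution for $W_{t_0}$ with $du\in\mathcal O$ extends to a family of smooth solutions for $t$ near $t_0$, which is continuous in the $C^2$ topology.

$b)$ Let $t$ vary in a compact interval. Let $\mathcal K\subset\mathcal O$ be a closed set of matrices on which $|DW_t(F)|\leq C|F|$ and $C^{-1}\leq D^2W_t\leq C$. Then the smooth solutions with $du\in\mathcal K$ and $\int|du|^2\leq C$ are bounded in every $C^k$ norm.
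\end{lem}

\begin{proof}
$a)$ The linearized operator is elliptic and self-adjoint. As in Lemma \ref{lemconv}, its quadratic form is at least $\int D^2W(\nabla Y,\nabla Y)$, which is positive for $Y\neq0$. It is therefore invertible from $C^{2,\alpha}$ to $C^\alpha$, and the implicit function theorem applies.

$b)$ By \eqref{eqQ}, $\nabla du$ is bounded in $L^2$. Hence $du$ is bounded in $L^r$ for all $r<\infty$, and we may work in charts of uniform size. Differentiating the equation, we see that $h=\partial_ku$ solves a system $\dv(A\,Dh)=\dv f$, where $A$ is bounded and uniformly positive definite and $|f|\leq C(1+|du|^2)$. By the Meyers estimate \cite[Chapter V]{Gi}, $h$ is locally bounded in $W^{1,r}$ for some $r>2$, hence in a H\"older space. The Schauder estimates for elliptic systems then bound all derivatives.
\end{proof}

\section{Two families of energies}\label{chfam}
\begin{quote}
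We connect both $p$-energies to the Dirichlet energy. For the latter, a smooth solution exists by \cite{ES} and is a diffeomorphism by \cite{SY}.
\end{quote}

\subsection{Strategy of proof of Theorem \ref{thA}}

The first family is $W=|F|^p/p$, with parameter $p$. We need the following a priori estimate, which is proved in Chapter \ref{chjac}.

\begin{prop}\label{propjac}
For each compact interval $I\subset(1,\infty)$ there are $C,j_*>0$ such that, for $p\in I$, every smooth $p$-harmonic diffeomorphism in our homotopy class satisfies $|du|\leq C$ and $J\geq j_*$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thA} using Proposition \ref{propjac}]
Let $\mathcal A$ be the set of $p\in(1,\infty)$ for which the class contains a smooth $p$-harmonic diffeomorphism. It contains $2$. It is open by Lemma \ref{lemdef}.$a$ with $\mathcal O=\{F\neq0\}$.

Let $p_n\in\mathcal A$ converge to $p\in(1,\infty)$. The corresponding diffeomorphisms satisfy $2j_*\leq|du_n|^2\leq C^2$. By Lemma \ref{lemdef}.$b$, a subsequence converges smoothly to a $p$-harmonic map with $J\geq j_*$. This map is a covering of degree one, so $p\in\mathcal A$. Thus $\mathcal A=(1,\infty)$, and uniqueness of solutions ends the proof.
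\end{proof}

\subsection{Strategy of proof of Theorem \ref{thB}}

Now let $p>2$, let $N$ be hyperbolic, and let $W=(s_1^p+s_2^p)/p$. For $0<\eps\leq1$ we set $W_\eps=w_\eps(s_1)+w_\eps(s_2)$, where
\begin{equation}\label{eqw}
w_\eps(0)=w_\eps'(0)=0,\qquad w_\eps''(s)=(p-1)\Big(\frac{\eps+s^2}{1+\eps s^2}\Big)^{(p-2)/2}.
\end{equation}
Then $W_1$ is a multiple of $|F|^2$, and $W_\eps\to W$ in $C^1_{\rm loc}$ as $\eps\to0$.

\begin{prop}\label{propapp}
For each $\eps$ there is a smooth solution $u_\eps$ for $W_\eps$, and it is a diffeomorphism. There are $c,C>0$, independent of $\eps$, such that
\begin{equation}\label{eqexp}
\textstyle\int_M\exp\big(c\,W_\eps(du_\eps)\big)\leq C .
\end{equation}
Along a sequence $\eps\to0$, the maps $u_\eps$ converge uniformly to the Schatten $p$-harmonic map $u$. Moreover $du_\eps\to du$ and $P_\eps:=DW_\eps(du_\eps)\to P$, almost everywhere and in $L^r$ for all $r<\infty$.
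\end{prop}

This is proved in Chapter \ref{chapp}, and Theorem \ref{thB}.$a$ is deduced from it in Chapter \ref{chfib}. Let $\mathcal E(N)$ be the minimal Schatten energy. It is a continuous function on the Teichm\"uller space, since nearby surfaces are related by almost isometric diffeomorphisms. The next statement is proved in Chapter \ref{chtw}.

\begin{prop}\label{proptw}
Assume that $u$ collapses an annulus onto the geodesic $c$. Let $N_t$ be obtained from $N$ by a twist of length $t$ along $c$. Then $\mathcal E(N_t)>\mathcal E(N)$ for all $t\neq0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thB}.$b$ using Theorem \ref{thB}.$a$ and Proposition \ref{proptw}]
For each isotopy class $c$ of essential simple closed curves, let $\mathcal Z_c$ be the set of $N$ such that $\min_{1/n\leq|t|\leq n}\mathcal E(N_t)>\mathcal E(N)$ for all $n\geq 1$. It is a Borel set, and it meets each orbit of the twist flow at most once. In suitable Fenchel--Nielsen coordinates these orbits are parallel lines. By the theorems of Fubini and Kuratowski--Ulam, $\mathcal Z_c$ is null and meagre. Outside the countable union of the $\mathcal Z_c$, no annulus is collapsed and $u$ is a homeomorphism.
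\end{proof}

\section{A lower bound for the Jacobian}\label{chjac}
\begin{quote}
We prove Proposition \ref{propjac}. Here $u$ is a smooth $p$-harmonic diffeomorphism, and constants depend only on $M$, $N$, $I$ and the homotopy class.
\end{quote}

\subsection{Bounding the differential}

For $W=|F|^p/p$, the vector field in \eqref{eqboch} is
$$Z=\tfrac1pA\nabla|du|^p,\qquad A={\rm Id}+(p-2)\,du^*du/|du|^2 .$$
The eigenvalues of $A$ lie between $1$ and $p-1$, and \eqref{eqboch} gives $\dv(A\nabla|du|^p)\geq-C|du|^p$. The energy of $u$ is bounded, because $u$ is a minimizer. Moser's inequality yields
\begin{equation}\label{eqlip}
|du|\leq C .
\end{equation}

\subsection{A first order system}

We view $TM$ and $\mathcal L=u^*TN$ as Hermitian line bundles. In a positive orthonormal frame, let $\partial=\frac12(\nabla_1-i\nabla_2)$ and $\db=\frac12(\nabla_1+i\nabla_2)$ be the components of the covariant derivative. We normalize the curvature $k$ of a Hermitian line bundle so that $TM$ has curvature $K_M$. A section $s$ then satisfies
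\begin{equation}\label{eqcurv}
(\partial\db-\db\partial)s=\tfrac k2\,s,\qquad\text{and}\qquad d\,{\rm Im}(\nabla s/s)=-k\ \text{ where } s\neq 0 .
\end{equation}
Here and below, $2$-forms are identified with functions.

Let $\lambda=|du|^{p-2}$, $\Phi=\sqrt\lambda\,\partial u$ and $\Psi=\sqrt\lambda\,\db u$. The sections $\Phi$ and $\Psi$ belong to $\mathcal L\otimes TM^{-1}$ and $\mathcal L\otimes TM$, whose curvatures are $K_NJ-K_M$ and $K_NJ+K_M$. We set
$$\omega=|\Phi|^2-|\Psi|^2=\lambda J>0,\qquad T=|\Phi|^2+|\Psi|^2=\tfrac12|du|^p,$$
$$\mu=\Psi/\Phi,\qquad r=|\mu|<1,\qquad\delta=\frac\omega T=\frac{1-r^2}{1+r^2},$$
$$\tau=\partial\log T,\qquad q=\tfrac12\partial\log\lambda=\kappa\tau,\qquad\text{where }\ \kappa=\frac{p-2}{2p}.$$
The hypothesis $1<p<\infty$ means exactly that $|\kappa|<\frac12$.

\begin{lem}\label{lemsys}
There are smooth tensors $a$ and $b$ such that
\begin{equation}\label{eqsys}
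\partial\Phi=a\Phi+b\Psi,\quad\db\Phi=-q\Psi,\quad\partial\Psi=-\bar q\Phi,\quad\db\Psi=\bar b\Phi+\bar a\Psi .
\end{equation}
They satisfy
\begin{equation}\label{eqtau}
\partial\log\omega=a,\qquad\tau=a+(1+\delta)(\mu b-\bar\mu\bar q),
\end{equation}
\begin{equation}\label{eqomega}
\Delta\log\omega=4(|q|^2-|b|^2)-K_N|du|^2+2K_M .
\end{equation}
\end{lem}

\begin{proof}
The equation for $u$ is $\db(\lambda\partial u)+\partial(\lambda\db u)=0$. Together with $\db\partial u=\partial\db u$, it gives the two middle equalities in \eqref{eqsys}. The first equality and the conjugate of the last one form a linear system in $(a,b)$ of determinant $\omega$. This defines $a$ and $b$.

By \eqref{eqsys}, both $\partial|\Phi|^2-a|\Phi|^2$ and $\partial|\Psi|^2-a|\Psi|^2$ are equal to $b\Psi\bar\Phi-\bar q\Phi\bar\Psi$. Since $2\Psi\bar\Phi/T=(1+\delta)\mu$, this proves \eqref{eqtau}.

Let $U=|q|^2-|b|^2-\frac14\Delta\log\omega$ and $X=aq-\bar ab-\partial q-\db b$. The commutation rule \eqref{eqcurv}, applied to \eqref{eqsys}, gives
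$$U\Phi+X\Psi=\tfrac12(K_NJ-K_M)\Phi,\qquad-U\Psi-\bar X\Phi=\tfrac12(K_NJ+K_M)\Psi .$$
Multiply by $\bar\Phi$ and $\bar\Psi$ respectively, and add the real parts. We get $2U\omega=K_NJT-K_M\omega$. As $JT/\omega=\frac12|du|^2$, this is \eqref{eqomega}.
\end{proof}

\subsection{An integral estimate}

\begin{lem}\label{lemH1}
One has $\|\log\omega\|_{H^1(M)}\leq C$.
\end{lem}

\begin{proof}
We apply Stokes' formula to two $1$-forms. Both are globally defined because $u$ is a diffeomorphism.

{\bf First step.} Since $\Phi$ does not vanish, the form $\theta={\rm Im}(\nabla\Phi/\Phi)$ is smooth. Its differential $K_M-K_NJ$ has mean zero and is bounded by \eqref{eqlip}. Stokes' formula and the Poincar\'e inequality give
\begin{equation}\label{eqI1}
\textstyle\int_Md\log T\wedge\theta=-\int_M\log T\,d\theta\leq C\|\tau\|_{L^2}.
\end{equation}
By \eqref{eqsys}, $\frac12(\theta(e_1)-i\theta(e_2))=\frac1{2i}(a+\mu b+\bar\mu\bar q)$. Hence $d\log T\wedge\theta=2\,{\rm Re}\big(\bar\tau(a+\mu b+\bar\mu\bar q)\big)$. Eliminating $a$ with \eqref{eqtau}, we obtain
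\begin{equation}\label{eqP1}
d\log T\wedge\theta=2\,{\rm Re}\big(|\tau|^2+\kappa(2+\delta)\bar\mu\bar\tau^2-\delta\mu b\bar\tau\big).
\end{equation}

{\bf Second step.} The section $\xi=\Psi/\bar\Phi$ of $\mathcal L^2$ has norm $r$. By \eqref{eqsys}, $\partial\xi=-\bar q\omega/\bar\Phi^2$ and $\db\xi=\bar b\omega/\bar\Phi^2$. The form
$$\eta=r^{-2}\,{\rm artanh}(r^2)\,{\rm Im}(\bar\xi\,\nabla\xi)$$
is smooth. Since $\mathcal L^2$ has curvature $2K_NJ$,
$$d\eta=\frac{2(|\partial\xi|^2-|\db\xi|^2)}{1-r^4}-2K_NJ\,{\rm artanh}(r^2)=2\delta(|q|^2-|b|^2)+K_NJ\log\delta .$$
The last term is bounded, because $J=\frac12\delta|du|^2$. Therefore
\begin{equation}\label{eqI2}
\textstyle\int_M2\delta(|b|^2-|q|^2)\leq C .
\end{equation}

{\bf Third step.} We add the two integrands. By \eqref{eqP1} and the inequality $|b|^2-r|b||\tau|\geq-\frac14r^2|\tau|^2$,
$$d\log T\wedge\theta+2\delta(|b|^2-|q|^2)\geq2\,\beta(|\kappa|)\,|\tau|^2,$$
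where
$$\beta(x)=1-(2+\delta)rx-\delta x^2-\tfrac14\delta r^2 .$$
The function $\beta$ is concave, $\beta(0)\geq\frac34$, and
$$\beta(\tfrac12)=1-r-\tfrac14\delta(1+r)^2=(1-r)\Big(1-\frac{(1+r)^3}{4(1+r^2)}\Big)\geq0 .$$
So $\beta(|\kappa|)\geq\frac34(1-2|\kappa|)$. With \eqref{eqI1} and \eqref{eqI2}, this gives $\|\tau\|_{L^2}^2\leq C\|\tau\|_{L^2}+C$.

Thus $\tau$ and $q$ are bounded in $L^2$. So is $b$, by integration of \eqref{eqomega}, and so is $a=\partial\log\omega$, by \eqref{eqtau}. Finally, $J\leq C$ and $\int_MJ={\rm area}(N)$, so $J\geq1/C$ on a set of area at least $1/C$. On this set $2/C\leq|du|^2\leq C^2$, hence $|\log\omega|$ is bounded there. The Poincar\'e inequality concludes.
\end{proof}

\subsection{From the integral estimate to a pointwise bound}

\begin{proof}[Proof of Proposition \ref{propjac}]
As in \cite{IKO} and \cite{AJK}, we consider a negative power of $\omega$. Since $(1+\delta)r\leq1$, \eqref{eqtau} gives $|q|\leq|\kappa|(|a|+|b|+|q|)$. That is, $|q|\leq k(|a|+|b|)$ with $k=|\kappa|/(1-|\kappa|)<1$. It follows that $|q|^2-|b|^2\leq m|a|^2$ with $m=1/(1-k^2)$. By \eqref{eqomega} and \eqref{eqlip},
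$$\Delta\log\omega\leq m|\nabla\log\omega|^2+C,\qquad\text{hence}\qquad\Delta\omega^{-m}\geq-mC\,\omega^{-m}.$$
By Lemma \ref{lemH1} and Trudinger's inequality, $\omega^{-m}$ is bounded in $L^2$. By Moser's inequality it is uniformly bounded. So $\frac12|du|^p\geq\omega\geq1/C$. With \eqref{eqlip}, this bounds $\lambda$ from above, and $J=\omega/\lambda$ from below.
\end{proof}

\section{Approximation by diffeomorphisms}\label{chapp}
\begin{quote}
We prove Proposition \ref{propapp} by a second continuity argument. From now on $p>2$ and $N$ is hyperbolic.
\end{quote}

Let $\HH$ be the future sheet of $\{\ip yy=-1\}$ in the Minkowski space $\RR^{2,1}$, and let $\Gamma=\pi_1(M)$. Our maps lift to proper maps $\Mt\to\HH$, denoted by the same letters. They are equivariant under the holonomy $\rho$ of $N$. For $\xi\in\RR^{2,1}$, the gradient of $y\mapsto\ip\xi y$ on $\HH$ is $\xi^T=\xi+\ip\xi yy$, and $\nabla\xi^T=\ip\xi y\,{\rm Id}$.

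\subsection{The maps $u_\eps$ are injective}

One has $w_\eps(s)=h_\eps(s^2)$ with $h_\eps$ analytic near $[0,\infty)$. So $W_\eps(F)={\rm tr}\,h_\eps(F^*F)$ is smooth in $(\eps,F)$, and $\sigma$ is smooth, with eigenvalues $\sigma_i=w_\eps'(s_i)/s_i>0$. In the bases $(e_i)$ and $(f_i)$, writing $w=w_\eps$, the Hessian is
\begin{multline}\label{eqhess}
D^2W_\eps(G,G)=w''(s_1)G_{11}^2+w''(s_2)G_{22}^2\\
+\frac{w'(s_1)-w'(s_2)}{s_1-s_2}\,\frac{(G_{12}+G_{21})^2}2+\frac{w'(s_1)+w'(s_2)}{s_1+s_2}\,\frac{(G_{12}-G_{21})^2}2 .
\end{multline}
The two difference quotients are averages of $w''$. Hence Lemma \ref{lemdef} applies with no restriction on $du$, as long as $\eps$ stays away from $0$. The energies of the solutions are bounded for $0<\eps\leq 1$, by comparison with a fixed smooth map.

The set of $\eps\in(0,1]$ for which some smooth solution is a diffeomorphism contains $1$ and is open. To see that it is closed, we must show that a solution $u$ which is a smooth limit of diffeomorphisms $u_n$ has nonvanishing Jacobian. We use the argument of Lewy \cite{Le}; see \cite{AN} for its use with variable coefficients.

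Suppose that $J(x)=0$. Choose a unit spacelike vector $\xi$ orthogonal to $u(x)$ and to the image of $du(x)$. The function $\varphi=\ip\xi u$ on $\Mt$ vanishes at $x$ with its gradient, and it solves the linear elliptic equation
$$\dv(\sigma\nabla\varphi)=\dv(P^*\xi^T)=\ip P{du}\,\varphi .$$
It is not identically zero, since $u$ is onto. By the Hartman--Wintner theorem \cite{HW}, in suitable coordinates its Taylor expansion at $x$ begins with a nonzero harmonic polynomial of degree at least $2$. So $x$ is an isolated critical point of negative index, and $\ip\xi{u_n}$ has a critical point for large $n$. This is impossible, because $\xi^T$ does not vanish and $u_n$ is a diffeomorphism. The first assertion of Proposition \ref{propapp} follows.

\subsection{Passing to the limit}

By \eqref{eqw}, for $s>0$ the function $w''$ is nondecreasing and $w''/s^{p-2}$ is nonincreasing. Integration gives $w'\leq sw''\leq(p-1)w'$ and $sw'\leq pw$, hence $w'^2\leq pww''$. Moreover $w''(1)=p-1$ and $w''\leq C(1+s)^{p-2}$. Thus, uniformly in $\eps$,
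\begin{equation}\label{eqgrowth}
|F|^2+\sigma_1+\sigma_2\leq C(1+W_\eps(F)),\qquad|DW_\eps(F)|\leq C(1+|F|)^{p-1}.
\end{equation}
By \eqref{eqhess} and Cauchy--Schwarz, $\ip{DW_\eps}G^2\leq p\,W_\eps\,D^2W_\eps(G,G)$. So $|\nabla\sqrt{W_\eps(du_\eps)}|^2\leq pQ/4$. Since $\ip{P_\eps}{du_\eps}\leq pW_\eps(du_\eps)$, \eqref{eqQ} shows that $\sqrt{W_\eps(du_\eps)}$ is bounded in $H^1$. This is a form of the $H^1$ estimate of \cite{DU1}. Trudinger's inequality now gives \eqref{eqexp}.

By \eqref{eqexp} and \eqref{eqgrowth}, $du_\eps$ and $P_\eps$ are bounded in every $L^r$. Along a sequence, $u_\eps$ converges uniformly and weakly in $W^{1,p}$ to a map $u$. Let $E_\eps$ and $E$ be the energies of $W_\eps$ and $W$. The $L^r$ bounds give $E(u_\eps)-E_\eps(u_\eps)\to0$. For every competitor $u'$,
$$E(u)\leq\liminf E(u_\eps)\leq\limsup E_\eps(u_\eps)\leq\lim E_\eps(u')=E(u').$$
So $u$ is the Schatten $p$-harmonic map, and $u'=u$ shows that $E(u_\eps)\to E(u)$. Identify $u_\eps^*TN$ with $u^*TN$ by parallel transport along short geodesics. The norm $(\int s_1^p+s_2^p)^{1/p}$ is uniformly convex, hence $du_\eps\to du$ in $L^p$. After extraction, $du_\eps$ and $P_\eps$ converge almost everywhere, and therefore in every $L^r$. This proves Proposition \ref{propapp}.

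\section{The fibres of a Schatten $p$-harmonic map}\label{chfib}
\begin{quote}
We prove Theorem \ref{thB}.$a$. The fibres of $u$ are identified with the subdifferentials of a convex function, whose corners spread along complete geodesics.
\end{quote}

\subsection{The conjugate map}

Let $j$ be the rotation by $\pi/2$, on $M$ or on $\HH$. Consider the $\RR^{2,1}$-valued $1$-form $-jP_\eps j$ on $\Mt$. Its product with a constant vector $\xi$ is $X\mapsto\ip{jX}{P_\eps^*j\xi^T}$. This form is closed, because
$$\dv(P_\eps^*j\xi^T)=\ip\xi{u_\eps}\ip{P_\eps}{j\,du_\eps}=0 .$$
So $-jP_\eps j=dv_\eps$ for a map $v_\eps:\Mt\to\RR^{2,1}$ vanishing at a base point. By Proposition \ref{propapp}, $v_\eps$ converges locally uniformly to a map $v$, which lies in every $W^{1,r}_{\rm loc}$, and
$$dv=-jPj,\qquad v(\gamma x)=\rho(\gamma)v(x)+t_\gamma\quad(\gamma\in\Gamma)$$
for some vectors $t_\gamma$. This is the conjugate map of \cite{DU1}.

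Because $u_\eps$ is a diffeomorphism, $v_\eps$ parametrizes a convex surface with Gauss map $u_\eps$. We study it through its support function, as is usual in Minkowski geometry.

Fix a Lorentz basis. Let $\bar u\in D$ be the image of $u$ in the Klein disk, so that $u=u_0\,(1,\bar u)$, and write $v=(v_0,\bar v)$. Set
$$\chi(y)=\sup_{x\in\Mt}\ip{v(x)}y\ \ \text{ for $y$ future timelike},\qquad f(z)=\chi(1,z)\ \ \text{ for }z\in D .$$
Let $S(y)$ be the set of $\xi\in\RR^{2,1}$ such that $\ip\xi\cdot\leq\chi$ with equality at $y$. For $y$ above $z$, the projection $\xi\mapsto\bar\xi$ identifies $S(y)$ with the subdifferential $\partial f(z)$. Below, $|R|$ is the Lebesgue measure of $R$.

\begin{lem}\label{lemchi}
The function $f$ is finite and convex, and $v(x)\in S(u(x))$ for all $x$.

$a)$ For each compact $K\subset D$ there is $C$ such that $|\partial f(R)|\leq C\,|R|\,(\log|R|)^2$ for all open sets $R\subset K$ with $0<|R|\leq\frac12$.

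$b)$ There is $C$ such that, for all $\alpha\leq\frac12$, $\beta>0$ and $\zeta\in\RR^2$,
$$\int_{\{|\bar u|<\alpha,\ |\bar v-\zeta|<\beta\}}|du|^p\leq C\alpha\beta .$$
\end{lem}

\begin{proof}
Define $f_\eps$ on $D$ by $f_\eps(\bar u_\eps)=\ip{v_\eps}{(1,\bar u_\eps)}$. Since $\ip{dv_\eps}{u_\eps}=0$,
$$\nabla f_\eps(\bar u_\eps)=\bar v_\eps,\qquad D^2f_\eps(d\bar u_\eps X,d\bar u_\eps X)=\ip{dv_\eps X}{du_\eps X}/u_{\eps,0}.$$
The bases $(e_i)$ and $(f_i)$ for $du_\eps$ can both be chosen positive. Then $dv_\eps e_1=\sigma_2s_2f_1$ and $dv_\eps e_2=\sigma_1s_1f_2$. Relative to the hyperbolic metric, $u_{\eps,0}D^2f_\eps$ thus has eigenvalues $\sigma_2s_2/s_1$ and $\sigma_1s_1/s_2$. So $f_\eps$ is convex and, on compact subsets of $D$,
\begin{equation}\label{eqMA}
\det D^2f_\eps\leq C\sigma_1\sigma_2,\qquad\ip{P_\eps}{du_\eps}\leq C\,J_\eps\,\Delta f_\eps ,
\end{equation}
where $\Delta$ is now the Euclidean Laplacian.

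A convex function is the supremum of its tangent planes, so $f_\eps(z)=\sup_x\ip{v_\eps(x)}{(1,z)}$. For $z\in K$ the supremum is attained in $\bar u_\eps^{-1}(K)$, which lies in a compact set independent of $\eps$. Hence $f_\eps\to f$ locally uniformly, and the first assertion follows.

$a)$ By \eqref{eqMA} and \eqref{eqgrowth},
$$\int_R\det D^2f_\eps\leq C\int_{\bar u_\eps^{-1}(R)}(1+W_\eps)^2J_\eps\leq C(1+t)^2|R|+Ce^{-ct/2}$$
for all $t>0$. Here we used a change of variables where $W_\eps\leq t$, and \eqref{eqexp} together with $J_\eps\leq C(1+W_\eps)$ elsewhere. Choose $e^{-ct/2}=|R|$. Monge--Amp\`ere measures converge weakly under locally uniform convergence \cite[Chapter 1]{Gu}, so the bound passes to the open set $R$ in the limit.

$b)$ Each $\partial_if_\eps$ increases along the lines of direction $i$. So the integral of $\Delta f_\eps$ over $\{|z|<\alpha,\ |\nabla f_\eps-\zeta|<\beta\}$ is at most $8\alpha\beta$. Now apply \eqref{eqMA}, a change of variables and Fatou's lemma, noting that $\ip P{du}=s_1^p+s_2^p$.
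\end{proof}

\subsection{The pair $(u,v)$ is injective}

\begin{lem}\label{lemgraph}
The map $(u,v)$ is a homeomorphism from $\Mt$ onto the closed set $\{(y,\xi)\in\HH\times\RR^{2,1}:\xi\in S(y)\}$.
\end{lem}

\begin{proof}
The map is continuous and proper, so it suffices to show that the preimage $K$ of each such pair $(y,\xi)$ is a single point. Choose the Lorentz basis so that $y=(1,0,0)$, and subtract $\xi$ from $v$ and $v_\eps$. Then $f\geq f(0)=0$ and $K=\{\bar u=\bar v=0\}$. By convexity $\bar u\cdot\bar v\geq0$, so $K$ is also the zero set of $\bar u+\bar v$.

{\bf First step.} {\it $K$ is nonempty and connected.} We use Minty's parametrization of monotone graphs. The map $\bar u_\eps+\bar v_\eps$ is a diffeomorphism onto its image, since it is $\bar u_\eps$ followed by the gradient of $f_\eps+\frac12|z|^2$. For $|\zeta|\leq\frac18$ and $\eps$ small, the minimum of $f_\eps(z)+\frac12|z|^2-\zeta\cdot z$ on $\{|z|\leq\frac12\}$ is interior. So the inverse $x_\eps$ of $\bar u_\eps+\bar v_\eps$ is defined on $\{|\zeta|\leq\frac18\}$, with values in a fixed compact set.

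The cluster points of $x_\eps(0)$ belong to $K$. If $x,x'\in K$, then $x=x_\eps(\zeta_\eps)$ and $x'=x_\eps(\zeta'_\eps)$ with $\zeta_\eps,\zeta_\eps'\to0$. A Hausdorff limit of the arcs $x_\eps([\zeta_\eps,\zeta'_\eps])$ is a connected subset of $K$ containing $x$ and $x'$.

{\bf Second step.} {\it $K$ is a point.} Let $h$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t=4^{-n}$, $n\geq1$, set
$$\varphi_n=h(|\bar u|/t)\,h(|\bar v|/t^{p-1}),\qquad U_n=\{|\bar u|<2t,\ |\bar v|<2t^{p-1}\}.$$
Then $\varphi_n=1$ on $U_{n+1}\supset K$, and $\varphi_n=0$ outside $U_n$. Let $p'=p/(p-1)$. Since $|dv|\leq C|du|^{p-1}$ on $U_1$, Lemma \ref{lemchi}.$b$ gives
$$\int|d\varphi_n|^{p'}\leq C\int_{U_n}\big(1+t^{-p}|du|^p\big)\leq C .$$
The forms $d\varphi_n$ are carried by disjoint sets. So the averages $\psi_n=(\varphi_1+\dots+\varphi_n)/n$ satisfy $\int|d\psi_n|^{p'}\leq Cn^{1-p'}$, and hence $\int|d\psi_n|\to0$.

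Identify $\Mt$ with $\RR^2$. If $K$ were not a point, one of its coordinate projections would contain an interval. On almost every line above this interval, $\psi_n$ is absolutely continuous and takes the values $0$ and $1$ in a fixed compact set. This bounds $\int|d\psi_n|$ from below, a contradiction.
\end{proof}

\subsection{Corners spread along geodesics}

When the Monge--Amp\`ere measure has bounded density, the next lemma is a theorem of Alexandrov \cite{Al}. The bound in Lemma \ref{lemchi}.$a$ is just strong enough for it to persist.

\begin{lem}\label{lemedge}
If $\partial f(z)$ contains two distinct points $\zeta$ and $\zeta'$, then both belong to $\partial f$ along the whole chord of $D$ through $z$ orthogonal to $\zeta-\zeta'$.
\end{lem}

\begin{proof}
After a rigid motion, the subtraction of an affine function and a rescaling of $f$, the two supporting functions are $\pm z_2$. So $f\geq|z_2|$, and we must show that the interval $\{f=0\}$ is the whole chord. If not, we may assume that $f(0)=0$ and $f(t,0)>0$ for $t>0$.

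For $r$ small, the function $G(t)=\min_{|z_2|\leq r}f(t,z_2)$ is convex and Lipschitz on $[0,r]$, and vanishes only at $0$. For $n$ large, define $t_n$ by $G(t_n)=4^{-n}$ and set $a_n=t_{n-1}-t_n$. Then $\sum a_n<\infty$ and $a_n\geq4^{-n}/C$.

Put $h=4^{-n}$, and consider
$$R=\{|z_1-t_n|<a_n,\ |z_2|<4h\},\qquad\ell(z)=2h+2h(z_1-t_n)/a_n .$$
On $\partial R$ one has $f\geq\ell$. Indeed $\ell=0$ on the left side, and $f\geq4h\geq\ell$ on the other three sides. At a point $z^*=(t_n,z_2^*)$ where $f=h$, one has $|z_2^*|\leq h$ and $f-\ell=-h$.

Therefore, whenever $a_n|\zeta_1|+5h|\zeta_2|<h$, the function $f-\ell-\zeta\cdot(z-z^*)$ attains its minimum over $\overline R$ inside $R$. This gives $|\partial f(R)|\geq2h/(5a_n)$. On the other hand $|R|=16ha_n\geq16^{-n}/C$, so Lemma \ref{lemchi}.$a$ gives $|\partial f(R)|\leq Cn^2ha_n$. Hence $a_n\geq1/(Cn)$, which contradicts $\sum a_n<\infty$.
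\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}.$a$]
By Lemma \ref{lemchi}.$a$, each convex set $\partial f(z)$ has measure zero. So each $S(y)$ is a point or a segment. By Lemma \ref{lemedge}, the points $y$ where it is a segment form a disjoint union of complete geodesics $L$, and $S(y)$ is a fixed segment $S_L$ along each of them. This segment is parallel to the unit vector $\nu_L\in\RR^{2,1}$ orthogonal to $L$. The family is $\Gamma$-invariant, with $S_{\gamma L}=\rho(\gamma)S_L+t_\gamma$. In particular the Minkowski length of $S_L$ is constant on each orbit.

Each orbit is locally finite. Otherwise, infinitely many translates of $L$ would converge to a geodesic, and would cross a compact segment of $D$ at angles bounded from below. The restriction of $f$ to this segment is convex and Lipschitz, and its derivative would have infinitely many jumps of size bounded from below. This is absurd.

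So the geodesics $L$ project to disjoint simple closed geodesics of $N$, and there are at most $3g-3$ of these. By Lemma \ref{lemgraph}, $u$ is a proper bijection above their complement, and $u^{-1}(L)\simeq L\times S_L$. The stabilizer of $L$ preserves $S_L$ and its linear part fixes $\nu_L$, so it acts trivially on $S_L$. The quotient is the required annulus.
\end{proof}

\section{Twisting the target}\label{chtw}
\begin{quote}
We prove Proposition \ref{proptw}. The point is that $u$ minimizes the energy separately on each side of a collapsed annulus.
\end{quote}

\subsection{A partition of unity}

Let $L$ be a lift of $c$ and let $\nu=\nu_L$ be one of its two unit normals. The function $\ip\cdot\nu$ maps $S_L$ onto an interval $[m_-,m_+]$ with $m_-<m_+$. Any $y\in\HH$ can be written $y=y'+\ip y\nu\nu$, where $y'$ is a positive multiple of a point of $L$. For $\xi\in S(y)$ and $\xi'\in S_L$, monotonicity of the subdifferential gives
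$$0\leq\ip{\xi-\xi'}{y-y'}=\ip y\nu\,\ip{\xi-\xi'}\nu .$$
So $\psi=\ip v\nu$ is at least $m_+$ where $\ip u\nu>0$, and at most $m_-$ where $\ip u\nu<0$. Let $\theta_\nu$ be the function $(\psi-m_-)/(m_+-m_-)$ truncated to $[0,1]$. It is continuous and lies in $W^{1,p}_{\rm loc}$, and $\theta_\nu+\theta_{-\nu}=1$.

Since $\nabla\psi=-jP^*j\nu^T$ and $PjP^*=(\det P)j$, one has $P\nabla\psi=(\det P)\,\nu^T$. On the open set $\{0<\theta_\nu<1\}$ the map $u$ takes values in $L$, so $\det P=0$. Hence $P\nabla\theta_\nu=0$ almost everywhere on $\Mt$.

For each component $\Omega$ of the complement in $\HH$ of the lifts of $c$, let $\theta_\Omega$ be the product of the $\theta_\nu$ over the inward normals to $\partial\Omega$. Locally, only finitely many factors differ from $1$. These functions form a $\Gamma$-equivariant partition of unity, and
\begin{equation}\label{eqfree}
P\,\nabla\theta_\Omega=0 .
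\end{equation}
The support of $\theta_\Omega$ is compact modulo the stabilizer $\Gamma_\Omega$. The open set $\{\theta_\Omega>0\}$ is connected: by Lemma \ref{lemgraph}, it consists of the connected set $u^{-1}(\Omega)$ and of the adjacent strips, each deprived of its far side.

\subsection{Comparing the energies}

\begin{proof}[Proof of Proposition \ref{proptw}]
Let $\rho_t$ be the holonomy of $N_t$. By definition of the twist, there are isometries $g_\Omega$ of $\HH$ with $g_{\gamma\Omega}=\rho_t(\gamma)g_\Omega\rho(\gamma)^{-1}$, such that $g_\Omega^{-1}g_{\Omega'}$ is a translation of length $|t|$ whenever $\Omega$ and $\Omega'$ are adjacent.

Let $u'$ be the $\rho_t$-equivariant minimizer. The section $Y_\Omega=\exp_u^{-1}(g_\Omega^{-1}u')$ is $\Gamma_\Omega$-invariant. We test the equation of $u$ on $\Mt/\Gamma_\Omega$ with $\theta_\Omega Y_\Omega$. By \eqref{eqfree}, this gives $\int\theta_\Omega\ip P{\nabla Y_\Omega}=0$. Lemma \ref{lemconv} then yields
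$$\int_{\Mt/\Gamma_\Omega}\theta_\Omega\,W(du')\geq\int_{\Mt/\Gamma_\Omega}\theta_\Omega\,W(du).$$
Summing over the one or two orbits of components, we obtain $\mathcal E(N_t)\geq\mathcal E(N)$.

Assume equality. By Lemma \ref{lemconv}, $|Y_\Omega|$ is constant on $\{\theta_\Omega>0\}$, and it vanishes at almost every point of this set where $J\neq0$. Such points have positive measure. Indeed, for $\varphi\in C_c(\Omega)$,
$$\textstyle\int\varphi(u)J=\lim\int\varphi(u_\eps)J_\eps=\int_\Omega\varphi .$$
Hence $u'=g_\Omega u$ on $\{\theta_\Omega>0\}$. For adjacent $\Omega$ and $\Omega'$, these two sets meet in the interior of a strip. So $g_\Omega^{-1}g_{\Omega'}$ has a fixed point in $\HH$, and $t=0$.
\end{proof}

The proof of Theorem \ref{thB} is now complete.

\end{document}
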